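\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathbb V}
\newcommand{\M}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\vs}{\mathrm{vs}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\LS}{LS}
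\DeclareMathOperator{\GL}{GL}

\title{Hodge structures on multiplicity algebras\\ and hyperbolicity of very stable loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the multiplicity algebras of very stable $\GL_n$ Higgs bundles, of any type, are the Hodge-graded fibres of a polarized variation of Hodge structure. Once the determinant is fixed, its period map is an immersion. Hence, for fixed determinant, the very stable locus of every fixed point component is Kobayashi hyperbolic and all its subvarieties are of log general type. This applies in particular to the complement of the wobbly divisor in the moduli space of vector bundles. The signature of the polarization is the degree of the Hitchin map on the even upward flow.
\end{abstract}

\section{Introduction}

Very stable vector bundles, those with no nonzero nilpotent Higgs field, go back to Drinfeld and Laumon \cite{Lau88}. Hausel and Hitchin \cite{HH} extended the notion to Higgs bundles as follows. Fix a smooth complex projective curve $C$ of genus $g\ge2$ with canonical bundle $K$. Write $\M$ for the moduli space of \emph{stable} Higgs bundles $(E,\Phi)$ of rank $n\geq 2$ and degree $d$, and
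$$h:\M\to\cA:=\bigoplus_{i=1}^nH^0(C,K^i)$$
for the Hitchin map. The group $\T=\C^\times$ scales $\Phi$. The upward flow $W^+_\cE$ of a fixed point $\cE$ is the affine space of points which tend to $\cE$ as $\lambda\to0$. The point $\cE$ is \emph{very stable} if $W^+_\cE\cap h^{-1}(0)=\{\cE\}$. Its \emph{multiplicity algebra} \cite{Hau} is then the finite dimensional graded algebra
$$Q_\cE=\bigoplus_{k\geq0} Q^k_\cE:=\C[W^+_\cE]/(h).$$

For $\cE$ of type $(1,\dots,1)$ this is the cohomology ring of a product of Grassmannians \cite{Hau}. Gonz\'alez and Hausel \cite{GH} used such cohomological models to study the Hitchin map on the even upward flow, the part of $W^+_\cE$ fixed by $-1\in\T$. They related its degree to the signature of a Hermitian symmetric space. For other types Hitchin \cite{Hit} found that $Q_\cE$ can vary continuously with $\cE$, already for vector bundles of rank two. So it cannot always be the cohomology ring of a variety. We will show that the right replacement is a variation of Hodge structure.

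Let $F$ be a connected component of $\M^\T$ and let $F^{\vs}\subset F$ be its very stable locus. The symplectic form turns a vector $v\in T_\cE F$ into a function of weight one on $W^+_\cE$, and so into a class $\bar v\in Q^1_\cE$.

\begin{theorem}\label{vhs}
There is a polarized complex variation of Hodge structure $\V$ on $F^{\vs}$ with the following property. For every $\cE\in F^{\vs}$ there is an isomorphism of graded vector spaces
$$\gr\V_\cE\cong Q_\cE$$
under which the derivative of the period map along $v\in T_\cE F$ is multiplication by $\bar v$.
\end{theorem}

Here $\gr$ refers to the Hodge filtration, indexed increasingly from $0$. Thus the equivariant multiplicity $\sum_k\dim Q^k_\cE\,q^k$ of \cite{HH} is always a Hodge polynomial. In Corollary~\ref{signature} we deduce that the degree of the even Hitchin map is a signature for very stable Higgs bundles of every type.

Our main application concerns the geometry of the very stable locus itself. For a line bundle $L$ of degree $d$, let $F^{\vs}_L\subset F^{\vs}$ be the smooth quasi-projective subvariety where $\det E\cong L$.

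\begin{theorem}\label{hyp}
For all $C$, $n$, $d$, $F$ and $L$ the following hold.
\begin{enumerate}
\item The variety $F^{\vs}_L$ is Kobayashi hyperbolic.
\item Every holomorphic map from a punctured disc to $F^{\vs}_L$ extends to a holomorphic map from the disc to any projective compactification.
\item Every irreducible closed subvariety of $F^{\vs}_L$ of positive dimension is of log general type. The fundamental group of a desingularization of it has infinite image in that of $F^{\vs}_L$.
\end{enumerate}
In particular this holds for the moduli space of very stable vector bundles of rank $n$ and determinant $L$.
\end{theorem}

The moduli space of stable bundles with fixed determinant is unirational. By the theorem, every nonconstant entire curve in it passes through a wobbly bundle.

Earlier work on the wobbly locus has mostly concerned its codimension and components; see \cite{PP,FK} for vector bundles and \cite{PN} for fixed points of length two. The fundamental group of its complement in an intersection of two quadrics is studied in \cite{BM}. The closest precedents for Theorem~\ref{vhs} come from the geometric Langlands programme. The Hecke eigensheaves of Beilinson and Drinfeld \cite{BD} have a filtration by the order of differential operators, whose associated graded is a line bundle on the nilpotent cone. Donagi and Pantev \cite{DP} proposed that non-abelian Hodge theory should relate eigensheaves to sheaves on Hitchin fibres. With Simpson \cite{DPS} they carried this out in rank and genus two for general spectral curves. For vector bundles, Theorem~\ref{vhs} is in the spirit of their proposal, at the nilpotent fibre.

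Section~\ref{bb} contains the algebra we need, including a criterion for a $Q_\cE$-module to be free. In Section~\ref{hecke} we put a Hodge structure on the eigensheaf of the uniformising local system and deform its associated graded to first order. Here we use the geometric Langlands theorem \cite{GR,GLC}. In Section~\ref{vanishing} we compute the Hodge filtration on certain $\T$-equivariant vanishing cycles. Finally, in Section~\ref{main} we obtain $\V$ as vanishing cycles of the eigensheaf and prove the two theorems.

\section{Bialynicki-Birula theory and multiplicity algebras}\label{bb}

In this section we describe the nilpotent cone near a very stable point and record two properties of $Q_\cE$.

\subsection{Homogeneous coordinates}

A function $f$ on a $\T$-variety has \emph{weight} $k$ if $f(\lambda y)=\lambda^kf(y)$. A fixed point $y$ of a smooth $\T$-variety $Y$ has an invariant affine neighbourhood with homogeneous \'etale coordinates centred at $y$. Let $Y^{\le0}$ be the smooth germ at $y$ on which the coordinates of positive weight vanish.

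\begin{lemma}\label{repel}
The ideal of $Y^{\le0}$ is generated by all the homogeneous functions of positive weight. If $Y'\subset Y$ is a smooth invariant subvariety through $y$, then $Y'\cap Y^{\le0}=(Y')^{\le0}$ as germs of schemes.
\end{lemma}

\begin{proof}
Each monomial in the Taylor series of a function of positive weight involves a coordinate of positive weight. This gives the first claim. The second follows because homogeneous functions on $Y'$ lift locally to homogeneous functions on $Y$.
\end{proof}

Recall from \cite{HH} that $\M$ is smooth of dimension $2r$, where $r=\dim\cA$, and that its symplectic form $\omega$ has weight one. At a fixed point $\cE$, both $\M^{\le0}$ and $W^+_\cE$ have dimension $r$. The latter is equivariantly isomorphic to the positive weight part of $T_\cE\M$. The nilpotent cone $\cN:=h^{-1}(0)$, with its scheme structure, has pure dimension $r$ \cite{Lau88}. It is therefore a local complete intersection.

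\begin{lemma}\label{smooth}
A fixed point $\cE$ is very stable if and only if $\cN_{\rm red}=\M^{\le0}$ as germs at $\cE$. In particular $F^{\vs}$ is open in $F$.
\end{lemma}

\begin{proof}
Suppose that $\cE$ is very stable. Homogeneous lifts of a basis of $Q_\cE$ generate $\widehat\cO_{\cN,\cE}$ as a module over the power series in the coordinates of weight $\le0$. Hence every function of sufficiently large weight vanishes in $\widehat\cO_{\cN,\cE}$, and the coordinates of positive weight are nilpotent there. So $\cN_{\rm red}\subset\M^{\le0}$, with equality for dimension reasons.

Conversely, equality of the germs makes $\cE$ an isolated point of $W^+_\cE\cap\cN$. This set is contracted to $\cE$ by $\T$, so it is a single point. Openness follows because the same coordinates, up to adding constants, serve at nearby points of $F$.
\end{proof}

\subsection{Multiplicity algebras}

Let $\cE\in F^{\vs}$. The form $\omega$ pairs $T_\cE F=(T_\cE\M)_0$ perfectly with $(T_\cE\M)_1$. So $v\mapsto\omega(v,\cdot)$ identifies $T_\cE F$ with the functions of weight one on $W^+_\cE$. This defines the map $v\mapsto\bar v\in Q^1_\cE$.

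\begin{lemma}\label{degreeone}
The variety $F^{\vs}_L$ is smooth, and $v\mapsto\bar v$ is an isomorphism $T_\cE F^{\vs}_L\cong Q^1_\cE$.
\end{lemma}

\begin{proof}
The relations of weight one in $Q_\cE$ are the components of $\tr\Phi$. These are the Hamiltonians for the action of the Jacobian by tensor product. So the kernel of the surjection $T_\cE F\to Q^1_\cE$ is the tangent space $H^1(C,\cO)$ to the Jacobian orbit. On this subspace the derivative of $\det:F\to{\rm Pic}^d(C)$ is multiplication by $n$. Hence $\det$ is smooth, and the tangent space to its fibre is a complement to the kernel.
\end{proof}

Choose homogeneous linear coordinates $a_1,\dots,a_r$ on $\cA$. Put $h_j=a_j\circ h$ and
$$B:=\C[\cA]/(a_1,\dots,a_r)^2.$$

\begin{lemma}\label{free}
Let $\widetilde N$ be a $\C[W^+_\cE]\otimes B$-module which is free of rank $\dim Q_\cE$ over $B$, and on which $h_j=a_j$ for all $j$. Then $N:=\widetilde N\otimes_B\C$ is a free $Q_\cE$-module of rank one. If $N$ is graded, it has a homogeneous generator.
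\end{lemma}

\begin{proof}
Write $\C[W^+_\cE]=\C[z_1,\dots,z_r]$ with homogeneous $z_i$, and choose an isomorphism of $B$-modules $\widetilde N\cong N\otimes B$. A polynomial $f$ acts as $f+\sum_ja_jD_j(f)$ with $D_j(f)\in\End N$. Put
$$Df=\sum_jD_j(f)e_j\in\End N\otimes\textstyle\bigwedge(e_1,\dots,e_r).$$
Then $D(ff')=(Df)f'+f\,Df'$. By this rule and the cyclicity of the trace, the functional
$$f_0\otimes\dots\otimes f_r\mapsto\tr(f_0\,Df_1\cdots Df_r)$$
vanishes on Hochschild boundaries. Antisymmetrization is a well defined map from differential forms to Hochschild homology \cite[\S1.3]{Lod}. So we get a linear functional on $r$-forms,
$$f_0\,df_1\wedge\dots\wedge df_r\longmapsto\sum_{\pi\in S_r}{\rm sgn}(\pi)\tr\big(f_0\,Df_{\pi(1)}\cdots Df_{\pi(r)}\big).$$
As $Dh_j=e_j$, its value on $dh_1\wedge\dots\wedge dh_r$ is $r!\,\dim N\cdot e_1\cdots e_r\neq0$. But this form equals $J\,dz_1\wedge\dots\wedge dz_r$, where $J$ is the Jacobian determinant of $h$. Hence $Jm\ne0$ for some $m\in N$, which we can take homogeneous in the graded case.

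The socle of the complete intersection $Q_\cE$ is spanned by $J$, so every nonzero ideal contains $J$. Thus $f\mapsto fm$ embeds $Q_\cE$ in $N$. The dimensions agree, so this is an isomorphism.
\end{proof}

\section{Hecke transformations of Hodge modules}\label{hecke}

In this section we construct the Hodge module and the deformation to which Lemma~\ref{free} will be applied.

\subsection{Hodge modules}

We use Saito's algebraic mixed Hodge modules \cite{Sai88,Sai90} with complex coefficients, that is, direct summands of complexifications of real ones (compare \cite[\S3.2]{DS}). On a quotient stack these are the equivariant objects; see \cite{Tub} for the six operations on stacks. All $D$-modules are left modules.

For a mixed Hodge module $M$ on a smooth stack, $\gr M=\bigoplus_p\gr_pM$ denotes the associated graded of the Hodge filtration. It is a coherent sheaf on the cotangent stack. We will use the following standard facts.

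\begin{enumerate}
\item[(H1)] Every simple perverse constituent of a mixed Hodge module underlies a polarizable pure Hodge module. This structure is unique up to tensoring with a one-dimensional Hodge structure (see \cite[1.13]{Del} and \cite{Sai90}).
\item[(H2)] The functor $\gr$ is exact, and $\gr M$ is Cohen--Macaulay \cite[5.1.13]{Sai88}.
\item[(H3)] Under $\gr$, smooth pull-back and projective direct image become derived pull-push along the cotangent correspondence, up to a line bundle \cite{Lau83}. The direct image is strict, so $\gr$ commutes with taking its cohomology modules \cite[2.14]{Sai90}.
\item[(H4)] On a quotient stack of finite type, the groups $\Ext^i(M,M')$ of the underlying perverse sheaves carry mixed Hodge structures compatible with the K\"unneth formula. As $\Ext^2$ vanishes for mixed Hodge structures, there is an exact sequence
$$0\to\Ext^1_{\rm MHS}(\C,\Hom(M,M'))\to\Ext^1_{\rm MHM}(M,M')\to\Hom_{\rm MHS}(\C,\Ext^1(M,M'))\to0.$$
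\end{enumerate}

\subsection{The Hecke functor}

Let $\Bun=\bigsqcup_d\Bun^d$ be the stack of vector bundles of rank $n$. Its cotangent stack parametrizes all Higgs bundles. Consider the stack of triples $(E,c,E')$ with $c\in C$, $E'\subset E$ and $E/E'\cong\C_c$. It has two projections, $p(E,c,E')=E'$ and $q(E,c,E')=(E,c)$. The Hecke functor, from sheaves on $\Bun$ to sheaves on $\Bun\times C$, is
$$H(M)=q_*p^*M[n].$$
Fix a nonempty open substack $U\subset\Bun^d$ of finite type. Choose an open substack $U'\subset\Bun^{d-1}$ of finite type containing $p(q^{-1}(U\times C))$. We write $(c,x)$, with $x\in K_c$, for a point of $T^*C$.

The next lemma is a scheme-theoretic form of a familiar computation of singular supports; compare \cite{NY}.

\begin{lemma}\label{CH}
Let $M$ be a mixed Hodge module on $U'$. Then $\det(x-\Phi(c))$ annihilates $\gr$ of every cohomology module of $H(M)$ on $U\times C$.
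\end{lemma}

\begin{proof}
The claim is local on $C$. So we may work over $C^\circ=C\setminus D$, for an effective divisor $D$ of large degree. Let $X\to U$ and $X'\to U'$ be the spaces of bundles trivialized along $D$. They are smooth schemes of the same dimension, and $T^*_EX=H^0(\End E\otimes K(D))$. The Hecke correspondence becomes a smooth scheme $P$ of dimension $\dim X+n$, with a smooth map $p:P\to X'$ and a projective bundle $q:P\to X\times C^\circ$.

Let $\mathcal H$ be the intersection of the subbundles $p^*T^*X'$ and $q^*T^*(X\times C^\circ)$ of $T^*P$. Suppose that $\Phi'$ and $(\Phi,x)$ define the same covector on $P$. We evaluate it on two kinds of tangent vectors. Regluing $E$ and $E'$ in the same way at a point other than $c$ shows that $\Phi'=\Phi$. In particular $\Phi$ preserves $E'$. Next we fix $E$ and move $c$, where locally $E'=\langle(z-c)e_1,e_2,\dots,e_n\rangle$. This shows that $x$ is the scalar by which $\Phi(c)$ acts on $E/E'$. (We normalize the sign of Serre duality so that no sign appears here.) Hence $\det(x-\Phi(c))$ vanishes at all points of $\mathcal H$.

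The evaluation $\Phi\mapsto\Phi(c)$ is onto, so the fibres of $\mathcal H\to P$ have dimension at most $\dim X-(n-1)$. This means that the two subbundles are transversal. Thus $\mathcal H$ is a vector bundle over $P$, and in particular it is reduced. So the map $\mathcal H\to T^*(X\times C^\circ)$ factors through the subscheme $\det(x-\Phi(c))=0$. By (H3) and transversality, $\gr H(M)$ is the direct image of a complex of $\cO_{\mathcal H}$-modules, and the lemma follows.
\end{proof}

\subsection{The uniformising eigensheaf}

Choose $K^{1/2}$. Let $\sigma$ be the $(n-1)$-st symmetric power of the rank two local system which uniformises $C$. It is irreducible and self-dual, and it underlies a polarized variation of Hodge structure. The Higgs bundle $\cE_0=\gr\sigma$ is the origin of the Hitchin section in degree zero. We also write $\sigma$ for the corresponding Hodge module on $C$.

Let $\LS$ be the derived stack of de Rham local systems of rank $n$, and let $\mathcal V$ be the universal local system. We use the geometric Langlands theorem in the following form.

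\begin{theorem}[\cite{GR,GLC}]\label{glc}
There is an equivalence $\text{\rm D-mod}(\Bun)\simeq{\rm IndCoh}_{\rm Nilp}(\LS)$ under which $H$ and its iterates, with their symmetric group actions, correspond to tensoring with copies of $\mathcal V$, up to shift. Let $A$ correspond to the direct image of $\C$ under $\sigma:{\rm Spec}\,\C\to\LS$, suitably shifted. Then $A$ is a regular holonomic $D$-module which is simple on each $\Bun^d$, and $H(A)\cong A\boxtimes\sigma$. The characteristic cycle of $A$ is the cycle of the scheme-theoretic nilpotent cone.
\end{theorem}

For the properties of $A$ see \cite[\S0.4 and \S6]{GR}. The formula for its characteristic cycle goes back to \cite{BD}.

\begin{lemma}\label{hodge}
On every open substack of finite type in $\Bun^d$, the module $A$ underlies a polarizable pure Hodge module.
\end{lemma}

\begin{proof}
We use the averaging functor of Frenkel, Gaitsgory and Vilonen \cite{FGV}. Consider the perfect complex $\cK=R\Gamma_{\rm dR}(C,\mathcal V\otimes\sigma^\vee)$ on $\LS$. As $\sigma$ is irreducible, $\cK$ is a vector bundle of rank $n^2(2g-2)$ in degree one away from the closed point $\sigma$. Fix $k>n^2(2g-2)$. Then $\Sym^k\cK$ is supported at $\sigma$. Its fibre there is nonzero, since it contains $\Sym^kH^0(C,\End\sigma)$.

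Let ${\rm Av}$ be the functor which corresponds to tensoring with $\Sym^k\cK$. Up to shift it is a direct summand of the following functor: apply $H$ a total of $k$ times, tensor with $(\sigma^\vee)^{\boxtimes k}$, and push forward along $C^k$.

Choose a point $i:{\rm Spec}\,\C\to\Bun^{d-k}$ with $i^!A\neq0$, and put $\delta=i_!\C$. Then ${\rm Av}(\delta)$ is a summand of a complex of mixed Hodge modules on $\Bun^d$. It is nonzero, because
$$\Hom^\bullet({\rm Av}(\delta),A)=\Hom^\bullet(\delta,A)\otimes(\Sym^k\cK)_\sigma^\vee\ne0.$$
Its image under the equivalence is supported at $\sigma$. So it lies in the category generated by $A$ under shifts and colimits. All its simple constituents are therefore restrictions of $A$, and (H1) applies.
\end{proof}

Put $\cG=\gr(A|_U)$, a coherent sheaf on $T^*U$.

\begin{proposition}\label{deform}
There is a coherent $\cO_{T^*U}\otimes B$-module $\widetilde\cG$, flat over $B$, such that $\widetilde\cG\otimes_B\C=\cG$ and $h_j=a_j$ on $\widetilde\cG$ for all $j$.
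\end{proposition}

\begin{proof}
By (H1) we can normalize the Hodge structure on $A|_{U'}$ so that $H(A)\cong A\boxtimes\sigma$ as Hodge modules on $U\times C$. Let $\Xi=\Ext^1_{U'}(A,A)$. By (H4) the identity of $\Xi$ is the class of an extension of mixed Hodge modules
$$0\to A\otimes\Xi^*\to\widetilde A\to A\to0$$
on $U'$. Then $H(\widetilde A)$ is an extension of $A\boxtimes\sigma$ by $(A\boxtimes\sigma)\otimes\Xi^*$. Since $A|_U$ and $\sigma$ are simple, the K\"unneth formula expresses its class as a pair of morphisms of mixed Hodge structures
$$\alpha:\Xi\to\Ext^1_U(A,A),\qquad\beta:\Xi\to H^1(C,\End\sigma).$$

The map $\beta$ is onto. Indeed, a class $b\in H^1(C,\End\sigma)$ defines a deformation $\sigma_b:{\rm Spec}\,\C[\epsilon]\to\LS$ over the dual numbers. By Theorem~\ref{glc}, the direct image of $\C[\epsilon]$ corresponds to a self-extension $A_b$ of $A$ with $H(A_b)\cong A_b\boxtimes_{\C[\epsilon]}\sigma_b$. So $\beta(A_b)=b$.

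Realize $\alpha$ and $\beta$ by extensions of mixed Hodge modules $A_\alpha$ and $\sigma_\beta$. They are flat modules over the square zero algebra $R=\C\oplus\Xi^*$. The product $A_\alpha\boxtimes_R\sigma_\beta$ is the Baer sum of $A_\alpha\boxtimes\sigma$ and $A\boxtimes\sigma_\beta$. By (H4) its class differs from that of $H(\widetilde A)$ by an element of $\Ext^1_{\rm MHS}(\C,\Xi^*)$. We absorb this element into the choice of $\sigma_\beta$. Passing to the associated graded then gives
\begin{equation}\label{product}
\gr H(\widetilde A)\cong\gr A_\alpha\boxtimes_{\gr R}\gr\sigma_\beta,
\end{equation}
and both factors are flat over $\gr R$.

The Hodge to de Rham spectral sequence for $\End\sigma$ degenerates. So $\gr H^1(C,\End\sigma)$ is the space of first order deformations of the Higgs bundle $\cE_0$, and the family $\gr\sigma_\beta$ has Kodaira--Spencer map $\gr\beta$. This map is onto, because morphisms of mixed Hodge structures are strict. Hence some homomorphism $\gr R\to B$ induces from $\gr\sigma_\beta$ the restriction $\cE_B$ of the Hitchin section to ${\rm Spec}\,B\subset\cA$. We define
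$$\widetilde\cG=\gr A_\alpha\otimes_{\gr R}B.$$

For $a\in\cA$, let $\chi_a(c,x)$ be the monic polynomial of degree $n$ in $x$ whose coefficients are the components of $a(c)$. By Lemma~\ref{CH} and \eqref{product}, the polynomial $\chi_{h(E,\Phi)}$ annihilates $\widetilde\cG\boxtimes_B\cE_B$. By the Cayley--Hamilton theorem so does $\chi_a$, where $a$ is the tautological $B$-point of $\cA$. Their difference has degree less than $n$ in $x$.

Now $x$ acts on $\cE_B$ by a companion matrix. So locally on $C$ the module $\cE_B$ has a basis $e,xe,\dots,x^{n-1}e$ over $\cO_C\otimes B$. Applying the difference to $m\otimes e$, we see that each of its coefficients annihilates every section $m$ of $\widetilde\cG$. This holds for all $c\in C$, so $h=a$ on $\widetilde\cG$.
\end{proof}

\section{Vanishing cycles at fixed points}\label{vanishing}

For a quasi-homogeneous isolated singularity, Steenbrink \cite{St} read off the Hodge filtration from the grading of the Jacobian ring. In this section we prove an analogue with coefficients in a Hodge module. The method is that of Saito's microlocal $V$-filtration \cite{Sai94}.

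Let $Z$ be a smooth $\T$-variety. We always let $\T$ act on $T^*Z$ by the natural lift composed with scaling of the fibres. The fibre coordinate dual to a coordinate of weight $k$ then has weight $1-k$.

Let $M$ be a $\T$-equivariant polarizable pure Hodge module on $Z$, and let $\Lambda\subset T^*Z$ be the reduced support of $\gr M$. Let $t:Z\to\C$ be a smooth function of weight one. Define $S\subset t^{-1}(0)$ as the scheme-theoretic preimage of $\Lambda$ under the section $dt$. Fix a $\T$-fixed point $z\in S$ and put $\xi=dt_z$, which is also fixed. We assume that
\begin{equation}\label{clean}
\Lambda\text{ is smooth at }\xi\quad\text{and}\quad S\text{ is smooth at }z.
\end{equation}
Choose homogeneous coordinates $(t,s,w)$ centred at $z$, where $s=(s_i)$ and $w=(w_j)$, such that $S=\{t=w=0\}$. Let $(\tau,\eta,u)$ be the dual fibre coordinates. We set
$$N:=\big(\gr M/(\tau-1,u,s)\gr M\big)_\xi.$$

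\begin{proposition}\label{micro}
Under the assumption \eqref{clean} the following hold.
\begin{enumerate}
\item The functions $\tau-1,u,s$ form a coordinate system on $\Lambda$ at $\xi$. So $N$ is a finite dimensional module, graded by the $\T$-action.
\item Near $z$, the vanishing cycles $\phi_tM$ are the direct image of a polarizable pure variation of Hodge structure $\V$ on $S$.
\item Up to a shift of degree there is a graded isomorphism $\gr\V_z\cong N$. If $s_i$ has weight zero, it identifies the derivative of the period map along $\partial_{s_i}$ with multiplication by $\eta_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
We shrink $Z$ to an invariant affine neighbourhood of $z$. We may assume that $\Lambda$ is smooth along $dt(S)$ and that $z$ is the only common zero of the coordinates. Identify $S$ with
$$dt(S)=\Lambda\cap\{\tau=1,\ t=\eta=u=0\}.$$

\emph{Step 1: coordinates on $\Lambda$.} As $\Lambda$ is a conic Lagrangian, the Liouville form vanishes on it. So $dt=0$ on $T\Lambda$ at points of $S$. The vectors $\partial_{s_i}$ are tangent to $\Lambda$ at these points, so also $d\eta_i=0$ on $T\Lambda$ there. A vector in $T_\xi\Lambda$ killed by $d\tau$ and $du$ is therefore tangent to $S$. If it is killed by $ds$ as well, it is zero. Counting dimensions gives (1).

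Let $I=(t,\eta,u)$, an ideal of functions on $\{\tau=1\}$. We have also shown that
\begin{equation}\label{order}
w_j\in I\quad\text{and}\quad\eta_i\in I^2\qquad\text{on }\Lambda\cap\{\tau=1\}.
\end{equation}

\emph{Step 2: the microlocal filtration.} Let $V^\bullet M$ be the decreasing $V$-filtration along $t$, with $t\partial_t-\gamma$ nilpotent on $\gr_V^\gamma M$. Then $\phi_tM=\bigoplus_{-1\le\alpha<0}\gr^\alpha_VM$, with the induced Hodge filtration up to shifts. The filtration $V$ induces one on each $G_p:=\gr_pM$. By the definition of Hodge modules \cite[\S3.2, \S5.1]{Sai88} we have:
\begin{enumerate}
\item[(a)] $tV^\gamma G_p=V^{\gamma+1}G_p$ for $\gamma>-1$;
\item[(b)] $\tau:\gr_V^\gamma G_p\to\gr_V^{\gamma-1}G_{p+1}$ is bijective for $\gamma<0$;
\item[(c)] each $\bigoplus_p\gr_V^\gamma G_p$ is finitely generated over $\cO_{t^{-1}(0)}[\eta,u]$.
\end{enumerate}
Put $\cP=\gr M/(\tau-1)\gr M$. This is the direct limit of the $G_p$ along $\tau$. Let $V^\beta\cP$ be the union of the images of the $V^{\beta-p}G_p$. This filtration is exhaustive, and $IV^\beta\cP\subset V^{\beta+1}\cP$. By (b),
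$$\gr_V^{\alpha+p}\cP\cong\gr_V^\alpha G_p\qquad(-1\le\alpha<0).$$
So we have an isomorphism of $\cO_{t^{-1}(0)}[\eta,u]$-modules
\begin{equation}\label{grV}
\gr_V\cP\cong\gr\phi_tM.
\end{equation}

We claim that
\begin{equation}\label{good}
V^\beta\cP=I\,V^{\beta-1}\cP\qquad\text{for }\beta\gg0.
\end{equation}
By (a), (b) and (c), there is $p_0$ such that $\gr_V^\gamma G_p=(\eta,u)\gr^\gamma_VG_{p-1}$ whenever $p\ge p_0$ and $\gamma+p\ge p_0$. Take $\beta,p\ge p_0$ and an element of $V^{\beta-p}G_p$. By subtracting elements of $(\eta,u)V^{\beta-p}G_{p-1}$, we can move it into $V^{\gamma+1}G_p=tV^\gamma G_p$ with $\gamma$ as large as we like. This proves \eqref{good}.

\emph{Step 3: restriction to the fibre.} By \eqref{order}, the functions $w_j$ and $\eta_i$ act nilpotently on $\gr_V\cP$. By \eqref{grV}, the characteristic variety of $\phi_tM$ therefore lies in the conormal bundle of $S$. So $\phi_tM=\V[\partial_w]$ is the direct image of a variation of mixed Hodge structure $\V$ on $S$, namely the common kernel of the $w_j$.

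It follows that $\gr_V\cP=(\gr\V)[u]$, where $\gr\V$ is locally free on $S$. Hence $(u,s)$ is a regular sequence on $\gr_V\cP$, and dividing by it commutes with taking $\gr_V$. The only point of the support of $\cP/(u,s)\cP$ at which $I$ vanishes is $\xi$. Thus for the induced filtration on $N$ we get
\begin{equation}\label{fibre}
\gr_VN\cong\gr\V_z,
\end{equation}
with $\eta_i$ acting as the derivative of the period map along $\partial_{s_i}$. This filtration is finite by \eqref{good}, since $I$ acts nilpotently on $N$.

\emph{Step 4: weights.} Let $k_i$ and $l_j$ be the weights of $s_i$ and $w_j$. The $\T$-action is generated by the vector field
$${\rm eu}=t\partial_t+\sum_ik_is_i\partial_{s_i}+\sum_jl_jw_j\partial_{w_j}.$$
As $M$ is equivariant, ${\rm eu}$ acts on its sections diagonalizably, with integer eigenvalues. On $\V$ we have $w_j\partial_{w_j}=-1$. So on the fibre $\V_z=\V/(s)\V$,
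$${\rm eu}=t\partial_t-\sum_jl_j.$$
Hence $t\partial_t$ is diagonalizable on $\V_z$, with integer eigenvalues in $[-1,0)$. That is, $t\partial_t=-1$ on $\V_z$. This operator is flat, so the same holds near $z$. Only the summand $\alpha=-1$ of $\phi_tM$ occurs, and its nilpotent monodromy operator is zero. The weight filtration is the monodromy filtration, so $\V$ is pure and polarizable. This is (2).

The grading of $\cP$ gives weight $k+p$ to an element of $G_p$ with ${\rm eu}$-eigenvalue $k$. We have just seen that ${\rm eu}$ is a scalar $k_0$ on $\V_z$. So $\gr_V^{p-1}N$ has pure weight $k_0+p$, and $V$ has no other jumps. As $V^\bullet N$ is a finite filtration by graded subspaces, $V^{p-1}N$ is the sum of the weight spaces of weight at least $k_0+p$. This identifies $\gr_VN$ with $N$, compatibly with multiplication by every $\eta_i$ of weight one. Together with \eqref{fibre} this proves (3).
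\end{proof}

\section{Hodge structures on very stable upward flows}\label{main}

In this section we apply Proposition~\ref{micro} to the eigensheaf $A$ and deduce the results of the introduction.

\subsection{Construction of the variation}

Take $U\subset\Bun^d$ large enough to contain the underlying bundles of all points of $\M$. Write $U=[X/G]$, with $X$ smooth and quasi-affine and $G=\GL_m\times\C^\times$. For $X$ we can take the $\C^\times$-bundle of an ample line bundle over an open subset of a Quot scheme. The scalar automorphisms of bundles form a central subgroup $\C^\times\subset G$ which acts trivially on $X$.

Let $\widetilde\M\subset T^*X$ be the open part of the zero fibre of the moment map which corresponds to stable Higgs bundles. Then $\pi:\widetilde\M\to\M$ is a principal $G/\C^\times$-bundle, and $\pi^*\omega$ is the restriction of the symplectic form of $T^*X$. We regard $A$ as a $G$-equivariant Hodge module on $X$, with reduced characteristic variety $\Lambda_X$. By Theorem~\ref{glc} we have $\Lambda_X\cap\widetilde\M=\pi^{-1}(\cN_{\rm red})$.

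Lift a point of $F$ to $\widetilde\M$. The weight decomposition of its underlying bundle gives a one-parameter subgroup $\rho:\T\to G$ which compensates the scaling of its Higgs field. Let $\T$ act on $X$ through $\rho$, and on $T^*X$ as in Section~\ref{vanishing}. Then $\pi$ is equivariant and the lift is fixed. The conjugacy class of the compensating subgroup in $G/\C^\times$ is constant along $F$. So
$$\widetilde F:=\pi^{-1}(F^{\vs})^\T\longrightarrow F^{\vs}$$
is a principal $G^\rho/\C^\times$-bundle, where $G^\rho$ is the centralizer of $\rho$, a connected group.

We will microlocalize $A$ along the repelling locus of $\rho$. For this we use the vanishing cycles of a universal linear combination of its equations; compare \cite{Dir}. Choose a finite dimensional $G$-stable space of functions which embeds $X$ in an affine space, and let $\Gamma$ be its part of positive weight. Set
$$Z=X\times\Gamma\times\C,\qquad t(x,f,y)=f(x)+y,\qquad M=A\boxtimes\cO_\Gamma\boxtimes\delta_0.$$
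Let $\T$ act on $\Gamma$ by multiplying a function of weight $k$ by $\lambda^{1-k}$, and on $\C$ with weight one. Then $t$ is a smooth function of weight one. It is also invariant under the diagonal action of $G^\rho$ on $X\times\Gamma$. Finally put
$$\widehat F=\{(x,f,0)\in Z^\T:df_x\in\widetilde F\}.$$
Every fixed covector at a point of $X^\T$ is the differential of an element of $\Gamma$ of weight one. So $\widehat F\to\widetilde F$ is a bundle of affine spaces.

\begin{lemma}\label{check}
Every $z=(x,f,0)\in\widehat F$ lies in $S$ and satisfies \eqref{clean}.
\end{lemma}

\begin{proof}
We have $\Lambda=\Lambda_X\times\Gamma\times T_0^*\C$, where $\Gamma$ is the zero section of $T^*\Gamma$. Let $Y\subset X$ be the zero scheme of the functions in $\Gamma$. Then, as a scheme,
$$S=\{(x',f')\in Y\times\Gamma:df'_{x'}\in\Lambda_X\}.$$
Functions of positive weight vanish at fixed points, so $z\in S$. By Lemma~\ref{smooth}, $\Lambda_X$ is smooth at $df_x$. So $\Lambda$ is smooth at $\xi=dt_z$.

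By Lemma~\ref{repel} the germ of $Y$ at $x$ is $X^{\le0}$, which is smooth. Near $x$, the map $Y\times\Gamma\to T^*_YX$ is a surjection of vector bundles, and $S$ is the preimage of $\Lambda_X\cap T^*_YX$. A fibre coordinate has positive weight exactly when the corresponding coordinate on $X$ has weight $\le0$. So the germ of $T^*_YX$ at $df_x$ is $(T^*X)^{\le0}$. By Lemma~\ref{repel} again, $\Lambda_X\cap T^*_YX=\Lambda_X^{\le0}$ is smooth there. Hence $S$ is smooth at $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vhs}]
By Lemma~\ref{check} and Proposition~\ref{micro}, the module $\phi_tM$ gives a polarizable variation of Hodge structure $\V$ on a neighbourhood of $\widehat F$ in $S$. We choose a polarization and restrict to $\widehat F$. Fix $z\in\widehat F$ lying over $\cE\in F^{\vs}$. We first identify the module $N$ of Proposition~\ref{micro}.

Let $\widehat\M=\widetilde\M\times\Gamma\times T^*_0\C\subset T^*Z$, and let $\hat\pi:\widehat\M\to\M$ be the projection. This map is smooth and equivariant, and the symplectic form of $T^*Z$ restricts to $\hat\pi^*\omega$. Near $\xi$, the sheaf $\gr M$ is the pull-back of $\cG$ to $\widehat\M$, and $\Lambda=\hat\pi^{-1}(\cN_{\rm red})$.

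Let $\Sigma\subset\widehat\M$ be the germ at $\xi$ cut out by $\tau-1,u,s$. By Proposition~\ref{micro}(1) it is smooth, and its tangent space is a complement to $T_\xi\Lambda$. By Lemma~\ref{smooth}, $\hat\pi$ therefore induces an equivariant isomorphism
$$T_\xi\Sigma\cong T_\cE\M/T_\cE\M^{\le0}.$$
So $\Sigma$ has only positive weights, and the coordinates of weight $\le0$ at $\cE$ pull back to zero on it. Thus $\hat\pi$ maps $\Sigma$ to $W^+_\cE$, and this map is \'etale. In this way $N$ becomes a graded $\C[W^+_\cE]$-module.

Both $\gr M$ and $\cO_{\hat\pi^{-1}(\cN)}$ are Cohen--Macaulay with support $\Lambda$ near $\xi$. The functions $\tau-1,u,s$ are coordinates on $\Lambda$. So on each of the two sheaves they form a regular sequence, and the length of the quotient is the multiplicity of the sheaf along $\Lambda$. The two multiplicities agree by Theorem~\ref{glc}. Hence
$$\dim N=\dim Q_\cE.$$
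By regularity of the sequence, the restriction to $\Sigma$ of the sheaf $\widetilde\cG$ of Proposition~\ref{deform} is still flat over $B$. It therefore satisfies the hypotheses of Lemma~\ref{free}. We conclude that, up to a shift of degree,
$$\gr\V_z\cong N\cong Q_\cE.$$

A vector $\hat v\in T_z\widehat F$ is a linear combination of those $\partial_{s_i}$ for which $s_i$ has weight zero. Let $v\in T_\cE F$ be its image. The derivative of the period map along $\hat v$ is multiplication by the same combination $\eta_{\hat v}$ of the $\eta_i$. Up to a fixed sign, the differential of $\eta_{\hat v}$ at $\xi$ is the symplectic pairing with $\hat v$. A function of weight one on $W^+_\cE$ is determined by its differential at $\cE$. So $\eta_{\hat v}$ acts on $Q_\cE$ as $\pm\bar v$. If necessary we remove the sign by multiplying the isomorphism by $(-1)^k$ in degree $k$.

It remains to descend along $\widehat F\to F^{\vs}$. The fibres of this bundle are bundles of affine spaces over $G^\rho/\C^\times$. The local system $\V$ is $G^\rho$-equivariant and $\C^\times$ is connected, so $\V$ is trivial on them. Hence the local system descends, together with its flat polarization. By the previous paragraph the period map is constant along the fibres, so the Hodge filtration descends too.
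\end{proof}

\subsection{Hyperbolicity}

\begin{proof}[Proof of Theorem~\ref{hyp}]
By Theorem~\ref{vhs}, the derivative of the period map along $v$ sends $1\in Q^0_\cE$ to $\bar v$. By Lemma~\ref{degreeone} this is nonzero for every nonzero $v\in T_\cE F^{\vs}_L$. So the period map of $\V$ on $F^{\vs}_L$ is an immersion.

In horizontal directions, the holomorphic sectional curvature of a period domain is bounded above by a negative constant \cite[\S9]{GS}. The pulled back Hermitian metric on $F^{\vs}_L$ satisfies the same bound, and (1) follows from the Ahlfors--Schwarz lemma.

Deng \cite[Theorem A]{Deng} proved the extension property (2) for every smooth quasi-projective variety with a polarized complex variation of Hodge structure whose period map has zero-dimensional fibres.

For (3), pull $\V$ back to a desingularization of the subvariety. Its period map is generically immersive, which implies log general type by \cite[Theorem 1.1]{BC}. If the monodromy were finite, the theorem of the fixed part \cite[\S7]{Sch} would make the variation constant on a finite cover. This is impossible for a generically immersive period map.
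\end{proof}

\subsection{Hitchin map on even upward flows}

Let $\theta=-1\in\T$. Following \cite{GH}, write $W^{2+}_\cE=(W^+_\cE)^\theta$ for the even upward flow and $h^\theta_\cE:W^{2+}_\cE\to\cA^\theta$ for the even Hitchin map. For very stable $\cE$ this map is finite. We define its degree to be zero when it is not onto.

\begin{corollary}\label{signature}
Normalize the flat Hermitian form polarizing $\V$ to be positive on the line $\gr_0\V$. Then for every $\cE\in F^{\vs}$ its signature equals $\deg h^\theta_\cE$.
\end{corollary}

\begin{proof}
Let $k_1,\dots,k_r$ be the weights of $W^+_\cE$, and $d_1,\dots,d_r$ those of $\cA$. By the Hodge--Riemann relations and Theorem~\ref{vhs}, the signature is the value at $q=-1$ of
$$\sum_k\dim Q_\cE^k\,q^k=\prod_{i=1}^r\frac{1-q^{d_i}}{1-q^{k_i}}.$$
This polynomial vanishes at $-1$ to order $\dim\cA^\theta-\dim W^{2+}_\cE$. If the order is zero, its value is the product of the even $d_i$ divided by the product of the even $k_i$. By the weighted B\'ezout theorem this is $\deg h^\theta_\cE$.
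\end{proof}

\begin{remark}
When $Q_\cE$ is the cohomology ring of a Grassmannian, Corollary~\ref{signature} gives back the signature of that Grassmannian, as in \cite[\S4.3]{GH}.
\end{remark}

\begin{remark}
On $F^{\vs}_L$ the variation $\V$ is of Calabi--Yau type: $\gr_0\V$ is a line bundle, and the derivative of the period map identifies the tangent bundle with $\Hom(\gr_0\V,\gr_1\V)$. For very stable vector bundles its Hodge numbers are the coefficients of
$$\prod_{i=2}^n(1+q+\dots+q^{i-1})^{(2i-1)(g-1)}.$$
For $n=g=2$ and trivial determinant we obtain Hodge numbers $(1,3,3,1)$ on the complement in $\mathbb P^3$ of a Kummer surface and its sixteen tropes. The nets of conics studied in \cite{Hit} are the quadratic relations of this infinitesimal variation of Hodge structure.
\end{remark}

\begin{remark}
Theorem~\ref{hyp} does not extend to the even very stable locus. In rank two all fixed points are even very stable \cite{GH}, while the moduli space of stable bundles with fixed determinant contains rational curves.
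\end{remark}

\begin{remark}
We have only treated $\GL_n$. The last step of Proposition~\ref{deform} uses that a principal nilpotent element has a cyclic vector in the standard representation, so a general reductive group would need a further argument.
\end{remark}

\begin{thebibliography}{99}

\bibitem{GLC} D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. F\ae rgeman, D. Gaitsgory, K. Lin, S. Raskin and N. Rozenblyum (in varying subsets). Proof of the geometric Langlands conjecture II--V. arXiv:2405.03648, 2409.07051, 2409.08670, 2409.09856.

\bibitem{BD} A. Beilinson and V. Drinfeld. Quantization of Hitchin's integrable system and Hecke eigensheaves. Manuscript.

\bibitem{BM} S. Bhattacharya and Y. Matsubara. Fundamental groups of complements of wobbly divisors in intersections of two quadrics. arXiv:2609.31421.

\bibitem{BC} Y. Brunebarbe and B. Cadorel. Hyperbolicity of varieties supporting a variation of Hodge structure. \emph{Int. Math. Res. Not.}, 2020. arXiv:1707.01327.

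\bibitem{Del} P. Deligne. Un th\'eor\`eme de finitude pour la monodromie. In \emph{Discrete groups in geometry and analysis}, Progr. Math. 67, 1987.

\bibitem{Deng} Y. Deng. Big Picard theorems and algebraic hyperbolicity for varieties admitting a variation of Hodge structures. \emph{\'Epijournal G\'eom. Alg\'ebrique} 7, 2023.

\bibitem{DS} M. Dettweiler and C. Sabbah. Hodge theory of the middle convolution. \emph{Publ. RIMS} 49, 2013.

\bibitem{Dir} B. Dirks. Fourier transform and Radon transform for mixed Hodge modules. arXiv:2405.19127.

\bibitem{DP} R. Donagi and T. Pantev. Geometric Langlands and non-abelian Hodge theory. \emph{Surveys in Differential Geometry} 13, 2009.

\bibitem{DPS} R. Donagi, T. Pantev and C. Simpson. Twistor Hecke eigensheaves in genus 2. arXiv:2403.17045.

\bibitem{FK} J. F\ae rgeman and M. Kj\ae rsgaard. Local constancy of the Betti automorphic category over the moduli of curves. arXiv:2610.12384.

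\bibitem{FGV} E. Frenkel, D. Gaitsgory and K. Vilonen. On the geometric Langlands conjecture. \emph{J. Amer. Math. Soc.} 15, 2002.

\bibitem{GR} D. Gaitsgory and S. Raskin. Proof of the geometric Langlands conjecture I: construction of the functor. arXiv:2405.03599.

\bibitem{GH} M. Gonz\'alez and T. Hausel. Hitchin map on even very stable upward flows. arXiv preprint, 2023.

\bibitem{GS} P. Griffiths and W. Schmid. Locally homogeneous complex manifolds. \emph{Acta Math.} 123, 1969.

\bibitem{Hau} T. Hausel. Enhanced mirror symmetry for Langlands dual Hitchin systems. \emph{Proceedings of the ICM 2022}. arXiv:2112.09455.

\bibitem{HH} T. Hausel and N. Hitchin. Very stable Higgs bundles, equivariant multiplicity and mirror symmetry. \emph{Invent. Math.} 228, 2022.

\bibitem{Hit} N. Hitchin. Multiplicity algebras for rank 2 bundles on curves of small genus. arXiv:2203.03424.

\bibitem{Lau83} G. Laumon. Sur la cat\'egorie d\'eriv\'ee des $D$-modules filtr\'es. In \emph{Algebraic geometry (Tokyo/Kyoto, 1982)}, Lecture Notes in Math. 1016, 1983.

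\bibitem{Lau88} G. Laumon. Un analogue global du c\^one nilpotent. \emph{Duke Math. J.} 57, 1988.

\bibitem{Lod} J.-L. Loday. \emph{Cyclic homology}. Springer, 1992.

\bibitem{NY} D. Nadler and Z. Yun. Spectral action in Betti geometric Langlands. \emph{Israel J. Math.} 232, 2019.

\bibitem{PP} S. Pal and C. Pauly. The wobbly divisors of the moduli space of rank-2 vector bundles. arXiv:1803.11315.

\bibitem{PN} A. Pe\'on-Nieto. Wobbly moduli of chains, equivariant multiplicities and ${\rm U}(n_0,n_1)$-Higgs bundles. arXiv:2303.08563.

\bibitem{Sai88} M. Saito. Modules de Hodge polarisables. \emph{Publ. RIMS} 24, 1988.

\bibitem{Sai90} M. Saito. Mixed Hodge modules. \emph{Publ. RIMS} 26, 1990.

\bibitem{Sai94} M. Saito. On microlocal $b$-function. \emph{Bull. Soc. Math. France} 122, 1994.

\bibitem{Sch} W. Schmid. Variation of Hodge structure: the singularities of the period mapping. \emph{Invent. Math.} 22, 1973.

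\bibitem{St} J. Steenbrink. Intersection form for quasi-homogeneous singularities. \emph{Compositio Math.} 34, 1977.

\bibitem{Tub} S. Tubach. Mixed Hodge modules on stacks. arXiv:2407.02256.

\end{thebibliography}
\end{document}
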